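# How the Weak Type (1,1) Maximal Constant Responds to a Small Change of Norm

Claude

*Autonomous unpublished manuscript*

**Abstract** Let Θ(K) be the best constant in the weak type (1,1) inequality for the centered maximal operator of a symmetric convex body K ⊂ ℝⁿ. If the norm is changed by a factor 1+ε, comparing volumes shows only that Θ changes by at most (1+ε)ⁿ. We determine the true effect near the Euclidean ball. For every ε ∈ [0,1], the largest value of Θ within distance 1+ε of the ball is 1+εn, up to powers of log n. We also show that large constants occur near every norm: each symmetric convex body lies within distance 1+ε of one with Θ ≥ cε²n/log¹⁰n. Hence no isomorphic assumption on the norm can improve the Stein–Strömberg bound O(n log n) by a power of n. The upper bound comes from an energy inequality. The lower bounds come from constraining two families of periodic statistics of a nearly Gaussian vector while keeping its density log-concave.

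**Keywords:** Banach–Mazur Distance, Convex Body, Hardy–Littlewood Maximal Function, Log-Concavity, Weak Type Inequality.

## 1 Introduction

A basic question in high-dimensional harmonic analysis is how maximal inequalities depend on the dimension and on the shape of the averaging sets. The $L^p$ bounds are dimension-free for Euclidean balls when $p>1$ (Stein, 1982), and for all symmetric convex bodies when $p=2$ (Bourgain, 1986). Much less is known at $p=1$.

Stein and Strömberg (1983) bounded the weak type (1,1) constant by $Cn\log n$ for every symmetric convex body and by $Cn$ for the Euclidean ball. Naor and Tao (2010) showed that $n\log n$ is optimal in a class of metric measure spaces, but their examples are not normed spaces. Aldaz (2011) proved that the constants for cubes are unbounded. After work of Aubrun (2009), Iakovlev and Strömberg (2013) obtained $cn^{1/4}$ for cubes, the largest published lower bound we know for any norm.

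Recently, Spector and Stockdale (2026) lowered the Euclidean bound to $C\sqrt n\log n$ by comparing ball averages with the heat semigroup. A pointwise comparison transfers this estimate to a body at distance $1+\varepsilon$ from the ball at the cost of a factor $(1+\varepsilon)^n$. It therefore gives nothing new once $\varepsilon$ exceeds $(\log n)/n$. This leaves open whether being nearly Euclidean helps at all.

We answer this question up to logarithmic factors. There are three results.

1. Every body within distance $1+\varepsilon$ of the ball has constant at most $C(1+\varepsilon n\log n)\log^2n$ (Theorem 1). The dependence on $\varepsilon n$ is linear instead of exponential.
2. Some such body has constant at least $c(1+\varepsilon n)/\log^8(2+\varepsilon n)$ (Theorem 2). The linear dependence is thus correct at every scale of $\varepsilon$.
3. Every symmetric convex body is within distance $1+\varepsilon$ of a body with constant at least $c\varepsilon^2n/\log^{10}n$ (Theorem 3).

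Several ingredients are classical. Testing the inequality on a lattice of point masses is the method of Aldaz (2011), and our covering estimate is the standard one for analytic functions (Kolmogorov and Tikhomirov, 1959). The upper bound adapts the energy identity of the Euler–Poisson–Darboux equation. It uses a weight of the kind employed for equations with $L^1$ data (Boccardo and Gallouët, 1989), followed by the Rademacher–Menshov chaining argument.

Section 2 states the problem and a criterion for a large constant. Section 3 constructs the density behind both lower bounds. Section 4 gives the main theorems, and Section 5 lists what remains open. All proofs are in the Appendix.

## 2 Problem Statement and a Periodic Criterion

Throughout, $n\ge2$, a *body* is an origin-symmetric convex body in $\mathbb R^n$, and $B$ is the Euclidean unit ball. The letters $c,C$ denote positive absolute constants that may change from line to line. Define
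$$M_Kf(x)=\sup_{t>0}\frac1{|K|}\int_K|f(x-tz)|\,dz .$$
Let $\Theta(K)$ be the least constant such that $\lambda|\{M_Kf>\lambda\}|\le\Theta(K)\|f\|_1$ for all $f$ and $\lambda>0$. It is at least 1 and is invariant under invertible linear maps. We study
$$\Theta_n(\varepsilon)=\sup\{\Theta(K):B\subset K\subset(1+\varepsilon)B\},\qquad 0\le\varepsilon\le1 .$$

To make $\Theta(K)$ large, we seek one measure whose averages at many radii have two properties. They should concentrate on disjoint sets, and they should have nearly the same height there. The next lemma makes this precise. Write $\pi:\mathbb R^n\to\mathbb R^k$ for the projection onto the first $k$ coordinates. The *marginal* of $K$ is the density of the image under $\pi$ of the uniform law on $K$.

**Lemma 1.** *Suppose the marginal of $K$ is at least $\varphi/2$, where $\varphi$ is the density of a random vector $Z$. Let $\mathbb T=\mathbb R^k/\Lambda$ be a torus with Haar probability measure, and let $u_t$ be the density of $tZ$ modulo $\Lambda$. Suppose there are radii $t_1,\dots,t_N$, disjoint sets $A_1,\dots,A_N\subset\mathbb T$, and numbers $b\in\mathbb R$, $L\ge1$ such that*
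$$\int_{A_j}u_{t_j}\ge\frac12,\qquad|\log u_{t_j}-b|\le L\ \text{ on }A_j .$$
*Then $\Theta(K)\ge cN/L$.*

## 3 A Constrained Log-Concave Density

Let $k$ be an even integer exceeding a large absolute constant $k_0$. Put
$$\ell=\log k,\qquad\omega=10\sqrt\ell,\qquad a=\frac1{4\omega^2},\qquad m=\lfloor k/\omega\rfloor .$$

### 3.1 Perturbing the Gaussian law

Let $p$ be the probability density on $\mathbb R$ proportional to $e^{-z^2/2}(1+a\cos\omega z)$. Its characteristic function is
$$\hat p(\xi)=\frac{e^{-\xi^2/2}+\frac a2e^{-(\xi-\omega)^2/2}+\frac a2e^{-(\xi+\omega)^2/2}}{1+ae^{-\omega^2/2}} .$$
If $Z_1$ has density $p$, then $\xi Z_1$ modulo $2\pi$ has density
$$q(\xi,\theta)=1+2\sum_{r\ge1}\hat p(r\xi)\cos r\theta$$
with respect to $d\theta/2\pi$.

Index the coordinates of $\mathbb R^k$ by $-k/2<i\le k/2$. For all integers $i$ set $\xi_i=\omega e^{i/(2k)}$, and for $0\le j\le m$ set $t_j=e^{j/(2k)}$. Coordinate $i$ will be reduced modulo $2\pi/\xi_i$. Since $t_j\xi_i=\xi_{i+j}$, dilating by $t_j$ only shifts the list of frequencies.

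### 3.2 Constraining two statistics

For $0\le j\le m$ define
$$S_j(z)=\sum_{-k/2<i\le k/2}\log q(\xi_{i+j},\xi_{i+j}z_i),\qquad T_j(z)=a\sum_{-k/2<i\le0}\cos(\xi_{i+j}z_i).$$
The first statistic governs the height of the average at radius $t_j$, and the second separates the radii. Let $s_j$ and $\tau_j$ be their means under $p^{\otimes k}$. Set
$$V(z)=-\sum_i\log p(z_i),\qquad D(z)=\max_{0\le j\le m}\max\{|S_j(z)-s_j|,|T_j(z)-\tau_j|\},\qquad W=V+\frac D4 .$$

**Lemma 2.**

*(i) For $1\le j\le m$, we have $|s_j-s_0|\le1$ and $\tau_j-\tau_{j-1}\ge a^2/4$.*

*(ii) The functions $V\pm S_j/4$ and $V\pm T_j/4$ are smooth and even, with Hessians between $I/4$ and $2I$. In particular, $W-|z|^2/8$ is even and convex.*

*(iii) We have $|S_j|,|T_j|\le k$ and $0\le W(z)-|z|^2/2\le2k$.*

### 3.3 Bounding the cost of the constraint

Under $p^{\otimes k}$, the statistics fluctuate on the scale $k^{1/2+o(1)}$. The next lemma shows that holding all of them near their means costs only a power of $\log k$ in the exponent.

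**Lemma 3.** *The integral $\mathcal Z=\int e^{-W}$ satisfies $\mathcal Z\ge\exp(-C\ell^{5/2})$.*

Any density dominated by a moderate multiple of $e^{-W}$ meets the criterion of Lemma 1.

**Proposition 1.** *Let $L\ge1$, and let $\varphi\le e^{L-W}$ be a probability density on $\mathbb R^k$. If the marginal of $K$ is at least $\varphi/2$, then*
$$\Theta(K)\ge\frac{ck}{\ell^{5/2}L^2}.$$

## 4 Upper and Lower Bounds

We begin with the upper bound, which does not use Section 3.

**Theorem 1.** *If $0\le\varepsilon\le1$ and $B\subset K\subset(1+\varepsilon)B$, then*
$$\Theta(K)\le C(1+\varepsilon n\log n)\log^2n .$$

For the lower bound, we place $W$ on $k\approx\varepsilon n$ coordinates and a quadratic form on the others. By Lemma 2(iii), the resulting level set is close to a ball.

**Theorem 2.** *For every $0\le\varepsilon\le1$ there is a body $K$ with $B\subset K\subset(1+\varepsilon)B$ and*
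$$\Theta(K)\ge\frac{c(1+\varepsilon n)}{\log^8(2+\varepsilon n)}.$$

Together, the two theorems give the following.

**Corollary 1.** *Uniformly in $\varepsilon\in[0,1]$, we have $\Theta_n(\varepsilon)=(1+\varepsilon n)\,n^{o(1)}$. In particular, $\Theta_n(n^{-\gamma})=n^{1-\gamma+o(1)}$ for $0\le\gamma\le1$.*

The same density can be inserted into an arbitrary norm.

**Theorem 3.** *For every body $K_0$ and every $0<\varepsilon\le1$ there is a body $K$ with $K_0\subset K\subset(1+\varepsilon)K_0$ and*
$$\Theta(K)\ge\frac{c\,\varepsilon^2n}{\log^{10}n}.$$

**Remark 1.** Fix $\varepsilon>0$. By Theorem 3 and the Stein–Strömberg bound, the supremum of $\Theta$ over any Banach–Mazur ball of radius $1+\varepsilon$ is $n^{1+o(1)}$, whatever its center. Assumptions such as bounded type 2 or cotype 2 constants therefore cannot yield a bound $O(n^{1-\delta})$.

**Remark 2.** The case $\varepsilon=0$ of Theorem 1 gives $\Theta(B)\le C\log^2n$, which improves the bound of Spector and Stockdale (2026).

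## 5 Conclusion

We have determined the worst weak type constant near the Euclidean ball up to logarithmic factors, and shown that almost linear constants occur near every norm. Table 1 collects the bounds, with absolute constants omitted.

| Bodies within distance $1+\varepsilon$ of | Lower bound for $\sup\Theta$ | Upper bound for $\sup\Theta$ |
|---|---|---|
| the Euclidean ball | $(1+\varepsilon n)/\log^8(2+\varepsilon n)$ | $(1+\varepsilon n\log n)\log^2n$ |
| an arbitrary body | $\varepsilon^2n/\log^{10}n$ | $n\log n$ (Stein–Strömberg) |

Table 1: Weak type constants in a neighborhood of a body.

We have not optimized the logarithmic factors. Our arguments do not decide whether $\Theta(B)$ is bounded or whether $\Theta(K)=O(n)$ for all bodies. They also give no new information about the cube itself.

## A Appendix

### A.1 Results from the literature

We use Prékopa's (1973) theorem that marginals of log-concave functions are log-concave, together with four further facts. Only Theorem 3 needs the last three.

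**(F1) Localization** (Naor and Tao, 2010, applied to a normed space). We have $\Theta(K)\le C(1+\Theta')$, where $\Theta'$ is the weak type constant when the radii are restricted to $[1,n]$.

**(F2) The $\ell$-position** (Figiel and Tomczak-Jaegermann, 1979; Pisier, 1989). Every body has a linear image whose norm and dual norm satisfy $\mathbb E\|\Gamma\|\cdot\mathbb E\|\Gamma\|_*\le Cn\log n$, where $\Gamma$ is standard Gaussian in $\mathbb R^n$.

**(F3) Concentration.** Let $Y\in\mathbb R^k$ have density $e^{-H}$ with $H-|y|^2/8$ convex. Let $F:\mathbb R^k\to\mathbb R^k$ be 2-Lipschitz, and let $G$ be standard Gaussian. For every norm and every $r\ge1$,
$$\mathbb P\big(\|F(Y)-\mathbb EF(Y)\|>Cr\,\mathbb E\|G\|\big)\le2e^{-r^2}.$$
In particular, $\mathbb E\|F(Y)-\mathbb EF(Y)\|\le C\,\mathbb E\|G\|$.

Indeed, by Caffarelli (2000), $F(Y)$ has the law of $h(G)$ for a 4-Lipschitz map $h$. For convex $\psi$ and an independent copy $G'$, the Maurey–Pisier inequality (Pisier, 1986) and comparison of covariances give
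$$\mathbb E\psi(h(G)-\mathbb Eh(G))\le\mathbb E\psi\big(\tfrac\pi2Dh(G)G'\big)\le\mathbb E\psi(2\pi G').$$
The claim follows because $\mathbb E\exp\{(\|G\|/(C\,\mathbb E\|G\|))^2\}\le2$.

**(F4) Isoperimetry** (Kannan, Lovász and Simonovits, 1995). Let $\mu$ be a log-concave probability measure, and let $E_1,E_2$ be at Euclidean distance at least 1. Then
$$\mu(E_1)\mu(E_2)\le C\,\mu\big((E_1\cup E_2)^c\big)\int|z|\,d\mu .$$

### A.2 The periodic construction

**Proof of Lemma 1.** Let $F\ge0$ be continuous on $\mathbb T$ with integral 1. Apply the weak type inequality to $F\circ\pi$ restricted to a large cube. Outside a boundary layer of bounded width, its average at radius $t_j$ is at least $\frac12(u_{t_j}*F)\circ\pi$. Letting the cube grow gives
$$\lambda\,|\{\max_j u_{t_j}*F>\lambda\}|_{\mathbb T}\le2\Theta(K).$$
Let $F$ run through an approximate identity. By Fatou's lemma, the same bound holds for $u^*=\max_ju_{t_j}$.

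Integrate against $d\lambda/\lambda$ from $e^{b-L-1}$ to $e^{b+L}$. Since the sets $A_j$ are disjoint,
$$2\Theta(K)(2L+1)\ge\sum_j\int_{A_j}\big(u_{t_j}-e^{b-L-1}\big)\ge(1-e^{-1})\frac N2.\qquad\blacksquare$$

**Proof of Lemma 2.** Let $\xi,\theta$ be complex, with $0.7\omega\le\operatorname{Re}\xi\le1.4\omega$ and $|\operatorname{Im}\xi|,|\operatorname{Im}\theta|\le1$. For $r\ge2$, each exponential in the numerator of $\hat p(r\xi)$ has modulus at most
$$\exp\{-r^2(0.04\omega^2-1)/2\}=(\sqrt e\,k^{-2})^{r^2}.$$
Also $|\cos r\theta|\le e^r$. Hence, uniformly on this region,
$$q(\xi,\theta)=1+ae^{-(\xi-\omega)^2/2}\cos\theta+O(k^{-8}).\tag{1}$$
In particular, $|\log q|\le1$ there. All the frequencies $\xi_{i+j}$ in use lie in $[0.77\omega,1.3\omega]$.

(i) The difference $s_j-s_0$ telescopes to at most $2m$ terms, with frequency indices in $(-k/2,-k/2+m]$ or $(k/2,k/2+m]$. These frequencies satisfy $|\xi-\omega|\ge0.2\omega$, so each term is $O(k^{-2})$ by (1). Similarly,
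$$\tau_j-\tau_{j-1}=a\{\hat p(\xi_j)-\hat p(\xi_{j-k/2})\}.$$
Here $0\le\xi_j-\omega\le1$, so $\hat p(\xi_j)\ge0.3a$, while $\hat p(\xi_{j-k/2})=O(k^{-2})$.

(ii) We have $|(\log(1+a\cos\omega z))''|\le2a\omega^2=1/2$. Thus the Hessian of $V$ lies between $I/2$ and $3I/2$. By (1) and Cauchy's estimates, $|\partial_\theta^2\log q|\le2a$ for real arguments. The Hessians of $S_j$ and $T_j$ are therefore diagonal, with entries at most $2a(1.3\omega)^2\le1$ in absolute value.

(iii) Every summand of $S_j$ and $T_j$ is bounded by 1, so $0\le D\le2k$. Finally, $V-|z|^2/2=k\{\log\sqrt{2\pi}+O(a)\}$. ∎

**Proof of Lemma 3.** We first cover the range of the statistics by few cells, and then use concavity to pass to their mean.

**Step 1.** Let $Y(z)$ be the vector of all the $S_j(z)$ and $T_j(z)$, and let $Q=[-\omega,\omega]^k$. We claim that $Q$ can be partitioned into $N\le\exp(C\ell^{5/2})$ cells, on each of which $Y$ varies by at most 1 in the maximum norm.

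For $z\in Q$, replace $\xi_{i+j}$ by $\xi_ie^s$ in the two definitions. This gives two functions of $s$ whose values at $s=j/(2k)\in[0,1/(2\omega)]$ are $S_j(z)$ and $T_j(z)$. By (1), both are holomorphic and bounded by $k$ within distance $r_0=1/(2\omega^2)$ of that segment.

Cover the segment by $C\omega$ intervals of length $r_0$. At each midpoint $s_*$, expand both functions as $\sum_dc_d((s-s_*)/r_0)^d$. The coefficients are real and satisfy $|c_d|\le k$. Record them to accuracy $1/4$ for $d\le d_0=\lceil\log_2(4k)\rceil$. Two points with the same record have values differing by at most $1/2+2k\,2^{-d_0}\le1$. There are at most $(Ck)^{C\omega\ell}$ records, which proves the claim.

**Step 2.** Define
$$\Psi(y)=\log\int\exp\{-V(z)-|Y(z)-y|_\infty/4\}\,dz .$$
By Lemma 2(ii), $V(z)+|Y(z)-y|_\infty/4$ is a maximum of functions jointly convex in $(z,y)$. Prékopa's theorem shows that $\Psi$ is concave. For $Z'\sim p^{\otimes k}$, Jensen's inequality gives
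$$\log\mathcal Z=\Psi(\mathbb EY(Z'))\ge\mathbb E\Psi(Y(Z')).$$
If $z'$ lies in a cell of probability $P$, then $\Psi(Y(z'))\ge\log P-1/4$. For every $z'$ we have $\Psi(Y(z'))\ge-k/2$, and $\mathbb P(Z'\notin Q)\le1/k$. A partition into $N+1$ sets has entropy at most $\log(N+1)$. Therefore $\log\mathcal Z\ge-1-\log(N+1)$. ∎

**Proof of Proposition 1.** Let $Z\sim\varphi$ and $\mathbb T=\prod_i\mathbb R/(2\pi/\xi_i)\mathbb Z$. Write $u_j$ for the density of $t_jZ$ on $\mathbb T$. Define on $\mathbb T$
$$Q_j(x)=\prod_iq(\xi_{i+j},\xi_ix_i),\qquad T(x)=a\sum_{-k/2<i\le0}\cos(\xi_ix_i).$$
Then $Q_j$ is the density of $t_jZ'$ for $Z'\sim p^{\otimes k}$. Moreover, $\log Q_j(t_jz)=S_j(z)$ and $T(t_jz)=T_j(z)$.

The hypothesis reads $\varphi\le e^{L-D/4}p^{\otimes k}$. It implies
$$u_j\le e^LQ_j,\qquad\mathbb P\{D(Z)>4(L+2)\}\le e^{-2}.$$
Also, the integral of $u_j$ over $\{u_j<e^{-2}Q_j\}$ is at most $e^{-2}$. Put $L_1=5L+11$. Since $|s_j-s_0|\le1$, the set
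$$A_j=\{x:\ |\log u_j(x)-s_0|\le L_1,\ |T(x)-\tau_j|\le L_1\}$$
satisfies $\int_{A_j}u_j\ge1-2e^{-2}\ge1/2$.

Keep only the indices $j$ divisible by $d=\lceil9L_1/a^2\rceil$. By Lemma 2(i), their values $\tau_j$ are more than $2L_1$ apart, so the corresponding sets are disjoint. There are at least $m/d\ge ck/(\omega^5L)$ of them. Lemma 1 completes the proof. ∎

### A.3 The upper bound

**Proof of Theorem 1.** By (F1), approximation and homogeneity, it suffices to treat smooth compactly supported $f\ge0$, radii in $[1,n]$, and the level $2e^3$.

**Step 1: differential identities.** Let $\mathbf n(z)$ be the outer unit normal of $K$, defined almost everywhere on $\partial K$. Set
$$\nu=\frac{\mathbf n}{\langle z,\mathbf n\rangle},\qquad d\sigma=\frac{\langle z,\mathbf n\rangle}{n|K|}\,d\mathcal H^{n-1}.$$
Then $\sigma$ is a probability measure on $\partial K$. Since $B\subset K$, we have $|\nu|\le1$. Since $\langle\nu,z\rangle=1$,
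$$|z-\nu|^2=|z|^2+|\nu|^2-2\le3\varepsilon .$$
With $t=e^s$, define the following functions of $(s,x)$:
$$u=\frac1{|K|}\int_Kf(x-tz)\,dz,\quad J=\frac1{|K|}\int_Kz\,f(x-tz)\,dz,\quad\beta=\int_{\partial K}f(x-tz)\,d\sigma .$$
Differentiation and the divergence theorem give
$$\partial_su=-t\operatorname{div}J=n(\beta-u),\tag{2}$$
$$\partial_sJ+(n+1)J=n\int z\,f(x-tz)\,d\sigma,\qquad t\nabla u=-n\int\nu\,f(x-tz)\,d\sigma .$$
Adding the last two identities, we obtain
$$t\nabla u+\partial_sJ=-(n+1)J+R,\qquad|R|\le n\sqrt{3\varepsilon}\,\beta .\tag{3}$$

**Step 2: the energy inequality.** Let $w(u)=(1+u)^{-3/2}$. Define $\Phi$ by $\Phi''=w$ and $\Phi(0)=\Phi'(0)=0$, and put
$$H(s)=\int\Big\{\Phi(u)+\frac12w(u)|J|^2\Big\}dx .$$
Since $\Phi(u)\le2u$ and $|J|\le2u$, we have $0\le H\le4\|f\|_1$. By (2), (3) and integration by parts,
$$H'=\int\Big\{-(n+1)w|J|^2+w\,J\cdot R+\frac n2|w'|u|J|^2-\frac n2|w'|\beta|J|^2\Big\}dx .$$
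Now $|w'|u\le\frac32w$ and $w^2/|w'|\le\frac23$. Also,
$$w|J||R|\le\frac n2\beta\Big(|w'||J|^2+3\varepsilon\frac{w^2}{|w'|}\Big)\le\frac n2|w'|\beta|J|^2+n\varepsilon\beta .$$
Since $\int\beta\,dx=\|f\|_1$, it follows that
$$H'\le-\frac n4\int w|J|^2dx+n\varepsilon\|f\|_1 .$$
Set $S=\lceil\log n\rceil+1$ and
$$\mathcal E(s,x)=\int_0^1\big(nw(u)|J|^2+n\varepsilon u\big)(s+r/n,x)\,dr .$$
Integrating the inequality for $H'$ over $[0,S+1]$ gives
$$\int_0^S\!\!\int\mathcal E\,dx\,ds\le C(1+\varepsilon nS)\|f\|_1 .\tag{4}$$

**Step 3: smoothing in the radius.** Let $\rho$ be the probability density on $[0,1]$ proportional to $r^6(1-r)^6$. In the $r$-integrals below, $u,J,\beta$ are evaluated at $(s+r/n,x)$. Put
$$\bar u=\int\rho\,u\,dr,\qquad\bar J=\int\rho\,e^{s+r/n}J\,dr,$$
so that $\partial_s\bar u=-\operatorname{div}\bar J$. Since $\beta\ge0$, (2) gives
$$u(s',x)\ge e^{-n(s'-s)}u(s,x)\quad\text{for }s'\ge s.\tag{5}$$
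Hence $\bar u\ge c(1-r)^7u(s+r/n,x)$.

Consider a point where $\bar u\le2$. There,
$$\int\frac{\rho^2+\rho'^2}{w(u)}\,dr\le C\int_0^1(1-r)^{10-21/2}\,dr\le C .$$
Two applications of the Cauchy–Schwarz inequality give
$$\Big(\int(\rho+|\rho'|)|J|\,dr\Big)^2\le\frac{C\mathcal E}n,$$
$$\Big(\int\rho\beta\,dr\Big)^2=\Big(\int(\rho-\rho')u\,dr\Big)^2\le\bar u\int\frac{(\rho-\rho')^2}{\rho}\,u\,dr\le C\int u\,dr .$$
The equality uses (2) and $\partial_s=n\partial_r$. Substitute (3) into $\nabla\bar u$ and integrate the term $\partial_sJ$ by parts in $r$. We conclude that, on $\{\bar u\le2\}$,
$$|\bar J|^2\le Ce^{2s}\mathcal E/n,\qquad|\nabla\bar u|^2\le Cne^{-2s}\mathcal E .$$

Fix a smooth $\chi$ with values in $[0,1]$, equal to 0 on $[0,1]$ and to 1 on $[2,\infty)$. Let $v=\chi(\bar u)$. Then $\partial_sv=-\operatorname{div}P+\zeta$, where $P=\chi'(\bar u)\bar J$ and $\zeta=\chi''(\bar u)\nabla\bar u\cdot\bar J$. At every point,
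$$|\nabla v|^2\le Cne^{-2s}\mathcal E,\qquad|P|^2\le Ce^{2s}\mathcal E/n,\qquad|\zeta|\le C\mathcal E .\tag{6}$$

**Step 4: chaining.** For a dyadic interval $I\subset[0,S]$ of length at most 1, let $v_I(x)$ be the average of $v$ over $s\in I$. Let $I'$ be one half of $I$, and put $d=v_{I'}-v_I$. Then
$$|d|\le1,\qquad|\nabla d|\le\frac1{|I|}\int_I|\nabla v|\,ds,\qquad d=\int_I\kappa(s)\,\partial_sv\,ds,$$
where $\kappa$ is a tent function with $|\kappa|\le1$. By (6),
$$\|d\|_2^2=\int_I\kappa\int(\nabla d\cdot P+d\,\zeta)\,dx\,ds\le\Big(\int_I\|\nabla v\|_2^2\int_I\|P\|_2^2\Big)^{1/2}+\int_I\|\zeta\|_1\le C\int_I\!\int\mathcal E .$$
Thus (4) bounds the sum of $\|d\|_2^2$ over each dyadic generation. Since $v^2\le\bar u$, we also have $\sum_{|I|=1}\|v_I\|_2^2\le S\|f\|_1$.

Take $N=\lceil\log_2n\rceil$. Telescope over the $N$ generations, bounding each maximum by the square root of a sum of squares. This yields
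$$\Big\|\max_{|I|=2^{-N}}v_I\Big\|_2^2\le C\{S+N^2(1+\varepsilon nS)\}\|f\|_1 .\tag{7}$$

Suppose $u(s,x)>2e^3$ for some $s\in[0,\log n]$. By (5), $v(\cdot,x)=1$ on $[s,s+2/n]$. This interval contains a dyadic interval of length $2^{-N}$, so the maximum in (7) equals 1 at $x$. Chebyshev's inequality completes the proof. ∎

### A.4 The lower bounds

In both proofs we may assume that the chosen $k$ exceeds $k_0$, since otherwise the claim follows from $\Theta\ge1$. Let $Z$ have density $e^{-W}/\mathcal Z$.

**Proof of Theorem 2.** Let $k$ be the largest even integer at most $\varepsilon n/10$, and put $h=(n-k)/2$. Integration by parts and Lemma 2(ii) give
$$k=\mathbb E\langle Z,\nabla W(Z)\rangle\ge\mathbb E|Z|^2/4 .$$
By Lemma 2(iii), $W\ge0$ and $\mathbb EW(Z)\le4k$. So there is an integer $b\in[1,8k]$ with $\mathbb P\{b-1\le W(Z)\le b\}\ge1/(16k)$. Consequently,
$$|\{W\le b\}|\ge\frac{e^{b-1}\mathcal Z}{16k}.$$
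Define the body
$$K=\{(z,y)\in\mathbb R^k\times\mathbb R^{n-k}:\ W(z)+|y|^2/2\le h+b\}.$$
By Lemma 2(iii), it lies between balls of squared radii $2(h+b)-4k$ and $2(h+b)$. The ratio of these numbers is at most $(n-k)/(n-5k)\le1+\varepsilon$. A dilate of $K$ therefore satisfies the required inclusions.

The marginal $\varphi$ of $K$ is proportional to $(1+(b-W)/h)_+^h$. This function is at most $e^{b-W}$ everywhere and at least 1 on $\{W\le b\}$. Hence $\varphi\le16ek\,e^{-W}/\mathcal Z$. By Lemma 3, Proposition 1 applies with $L=C\ell^{5/2}$, and gives $\Theta(K)\ge ck/\ell^{15/2}$. ∎

**Proof of Theorem 3.** We construct a log-concave density whose marginal is essentially $e^{-W}/\mathcal Z$ and whose level sets resemble $K_0$. We then select one level set.

Let $\eta=c_0\varepsilon$, and let $k$ be the largest even integer at most $c_1\eta^2n/\log^2n$. Here $c_0,c_1$ are small absolute constants. Write $\|\cdot\|$ and $\|\cdot\|_*$ for the norm of $K_0$ and its dual.

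**Step 1: choosing coordinates.** Put $K_0$ in the position (F2). Averaging over $k$-dimensional subspaces and using Markov's inequality, we find a subspace whose standard Gaussian vector $G$ satisfies $\mathbb E\|G\|\cdot\mathbb E\|G\|_*\le Ck\log n$. After a rotation and a dilation of $K_0$, this subspace is $\mathbb R^k$ and
$$\mathbb E\|G\|=\eta,\qquad\mathbb E\|G\|_*\le\frac{Cc_1\eta n}{\log n}.\tag{8}$$

Let $X_0$ be independent of $G$, with density proportional to $e^{-n\|x\|}$. Let $g$ be the density of $\pi X_0+3G$. It is smooth, even and log-concave. As a Gaussian convolution, it satisfies $-I/9\preceq\nabla^2\log g\preceq0$.

Put $U=W+\log g$. By Lemma 2(ii), $U$ is the maximum of at most $k$ smooth even functions $U_i$ with $0\preceq\nabla^2U_i\preceq2I$.

**Step 2: removing large slopes.** Define
$$N(z)=\max_i\|\nabla U_i(z)\|_*,\qquad A_0=\{N\le\eta n/2\},\qquad A=\{N\le\eta n\}.$$
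Each $\nabla U_i(Z)$ has mean zero. For small $c_1$, (8) and (F3) with $r=\log n$ give $\mathbb P(Z\notin A_0)\le n^{-10}$.

For $y\in\mathbb R^k$ we have $\|y\|_*\le C|y|\,\mathbb E\|G\|_*$, so $N$ is $(\eta n/2)$-Lipschitz. Thus $A_0$ and $A^c$ are at distance at least 1. Since $N(0)=0$, the set $A_0$ contains the unit ball.

Let $\tilde U$ be the supremum of the tangent planes of all the $U_i$ at all points of $A$. It is even and convex, with $\tilde U\le U$ and equality on $A$. Every slope has dual norm at most $\eta n$, so
$$0\le\tilde U(\pi x)-\tilde U(0)\le\eta n\|x\| .\tag{9}$$

Let $\tilde\mu$ be the log-concave probability measure with density proportional to $e^{-\tilde W}:=ge^{-\tilde U}$. We have $\tilde W\le W$, with equality on $A$. Its density on $A$ is therefore at most $e^{-W}/\mathcal Z$.

Along each ray, $\tilde W$ increases by at least $1/8$ between the origin and the unit sphere. By convexity, its radial derivative beyond that sphere is at least $1/8$. Since $\int\langle z,\nabla\tilde W\rangle\,d\tilde\mu=k$, we get $\int|z|\,d\tilde\mu\le8k+1$. Now (F4) gives
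$$\tilde\mu(A^c)\le Ck\,\frac{\tilde\mu(A\setminus A_0)}{\tilde\mu(A_0)}=Ck\,\frac{\mathbb P(Z\in A\setminus A_0)}{\mathbb P(Z\in A_0)}\le n^{-8}.$$
Hence $\tilde\mu$ is within $n^{-7}$ of the law of $Z$ in total variation.

**Step 3: lifting to $\mathbb R^n$.** Set $X=X_0+3G$. Reweight the joint law of $(X_0,G)$ by $e^{-\tilde U(\pi X)}$ and normalize. Under the new law, $\pi X\sim\tilde\mu$.

The conditional law of $G$ given $\pi X=z$ is unchanged. It has a log-concave density relative to the standard Gaussian law, and its mean is $-3\nabla\log g(z)$. By (F3) and (8),
$$\mathbb E\big[\|G\|\mid\pi X=z\big]\le3\|\nabla\log g(z)\|+C\eta,\qquad\mathbb E\|\nabla\log g(Z)\|\le C\eta .$$
By Markov's inequality and the total variation bound, there is an absolute constant $C_2$ such that $\{\|G\|\le C_2\eta\}$ has probability at least $0.9$ under the new law.

Condition on this event. The density of $X$ becomes
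$$\phi(x)\ \propto\ e^{-\tilde U(\pi x)}\int_{\{y\in\mathbb R^k:\,\|y\|\le C_2\eta\}}e^{-n\|x-3y\|-|y|^2/2}\,dy .$$
It is continuous, even and log-concave. Its marginal is at most $2e^{-W}/\mathcal Z$ on $A$, and gives $A^c$ mass at most $0.1$. By (9),
$$\Big|\log\frac{\phi(0)}{\phi(x)}-n\|x\|\Big|\le C\eta n(1+\|x\|).\tag{10}$$

**Step 4: selecting a level set.** Let $K^r=\{\phi\ge e^{-r}\phi(0)\}$ for $r>0$. Then $\phi$ is a mixture of the uniform laws on these bodies, with mixing density $\varpi(r)=\phi(0)e^{-r}|K^r|$. By (10),
$$\frac{(r/n-C\eta)_+}{1+C\eta}\,K_0\subset K^r\subset\frac{r/n+C\eta}{1-C\eta}\,K_0 .\tag{11}$$

Use the right inclusion to bound $\varpi$ outside $[n/2,2n]$, and the left inclusion to bound it from below on $[n,n+1]$. The function $xe^{-x}$ has a strict maximum at 1 and decays exponentially. So for small $c_0$, the mixing law gives $[n/2,2n]$ mass at least $0.9$.

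Within this interval, the values of $r$ with $\varpi(r)<1/(20n)$ have mass at most $0.1$. The values for which the marginal of $K^r$ gives $A^c$ mass above $1/2$ have mass at most $0.2$. Choose $r\in[n/2,2n]$ outside both exceptional sets, and let $K=K^r$.

By (11), a dilate of $K$ lies between $K_0$ and $(1+C\eta)K_0\subset(1+\varepsilon)K_0$. On $K$ we have
$$\frac1{|K|}\le20n\,\phi(0)e^{-r}\le20n\,\phi .$$
Let $\varphi$ be the marginal of $K$ conditioned on $A$. The marginal of $K$ is at least $\varphi/2$, and $\varphi\le80n\,e^{-W}/\mathcal Z$. By Lemma 3, Proposition 1 applies with $L=C\log^{5/2}n$. Hence
$$\Theta(K)\ge\frac{ck}{\log^{15/2}n}\ge\frac{c\,\varepsilon^2n}{\log^{10}n}.$$
Undoing the linear map of Step 1 preserves both the inclusions and $\Theta$. ∎
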